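\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ASI}{\textnormal{ASI}}
\newcommand{\asi}{\textnormal{asi}}
\newcommand{\HComp}{\textnormal{HComp}}
\newcommand{\supp}{\textnormal{supp}}
\newcommand{\res}{\upharpoonright}
\newcommand{\eps}{\varepsilon}

\title[The Locality of Homomorphism Problems]{ASI Algorithms, Computability, and the Locality of Homomorphism Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which finite promise homomorphism problems can be solved by the ASI algorithms of Qian and Weilacher. The answer is given by a single topological invariant $h$, which also governs two other subjects. The problem has computable solutions on all highly computable instances exactly when $h \geq 1$, and for finite $h$ its distributed complexity is $n^{1/(h+1)}$ up to logarithmic factors. For these problems, then, every computable coloring theorem and every sublinear distributed algorithm yields a Baire measurable coloring theorem. We also show that the ASI hierarchy is strict, and that on homomorphism problems its first level is decidable while its second is not.
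\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Many coloring theorems say that a graph which can be colored in one way by arbitrary means can be colored in a weaker way by constructive means. This paper is about the general form of such statements:

\begin{definition}\label{def:problem}
Let $\tau$ be a finite relational language with positive arities. A \textit{$\tau$-graph} is a locally finite graph $G$ together with a relation $R^G$ on $V(G)$ for each $R \in \tau$, such that distinct entries of a tuple in $R^G$ are always adjacent.

Let $A$ and $B$ be finite nonempty $\tau$-structures with $A \to B$, meaning that there is a homomorphism from $A$ to $B$. An \textit{instance} of the \textit{homomorphism problem} $(A,B)$ is a $\tau$-graph $G$ with $G \to A$. A \textit{solution} is a homomorphism from $G$ to $B$. When $A$ and $B$ are simple graphs, we take instances to be ordinary graphs, with adjacency as the only relation.
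\end{definition}

In computer science these are called promise constraint satisfaction problems \cite{KOWZ}. The basic example is $(K_k,K_q)$, the problem of $q$-coloring $k$-colorable graphs. A problem is in the class $\HComp$ if every highly computable instance, i.e.\ every computable instance with a computable degree function, has a computable solution. Schmerl \cite{schmerl} proved that $(K_k,K_q) \in \HComp$ exactly when $q \geq 2k-1$. By work of Conley and Miller \cite{CM} and Weilacher \cite{W2ends}, the threshold for Baire measurable colorings of Borel graphs is the same.

Qian and Weilacher \cite{QW} introduced ASI algorithms to account for coincidences of this kind. Roughly, an ASI-$s$ algorithm is handed a partition of the graph into $s+1$ sets, each made of finite pieces lying far apart, and it must color each piece after inspecting the nearby pieces. The problems solvable in this way form classes $\ASI(1) \supset \ASI(2) \supset \cdots$, with effective versions $\ASI_c(s)$. Problems in $\ASI_c(1)$ can be solved both computably and Baire measurably. Problems in $\ASI(s)$ have Borel solutions on Borel graphs of asymptotic separation index at most $s$, in the sense of \cite{CJMST}. The questions at the end of \cite{QW} ask whether these classes are distinct, and how far the implications can be reversed.

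We give an exact description of every level for homomorphism problems. In Section \ref{sec:joins} we build explicit finite structures $J_{s,N}(A)$, which are subdivided joins of $s+1$ copies of $A$. The \textit{height} $h(A,B) \in \omega \cup \{\infty\}$ is the supremum of those $s$ for which some $J_{s,N}(A)$ maps to $B$. Below, LOCAL is Linial's model of distributed computing \cite{linial}, $n$ is the number of vertices, and $\tilde O$ hides powers of $\log n$.

\begin{theorem}\label{thm:main}
Let $(A,B)$ be a homomorphism problem and $1 \leq s < \omega$. The following are equivalent:
\begin{enumerate}
    \item $h(A,B) \geq s$.
    \item $(A,B) \in \ASI_c(s)$.
    \item $(A,B) \in \ASI(s)$.
    \item $(A,B)$ has a deterministic LOCAL algorithm using $\tilde O(n^{1/(s+1)})$ rounds.
    \item $(A,B)$ has a randomized LOCAL algorithm using $o(n^{1/s})$ rounds.
\end{enumerate}
When $s=1$, these conditions are decidable from $A$ and $B$, and are also equivalent to:
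\begin{enumerate}
    \setcounter{enumi}{5}
    \item $(A,B) \in \HComp$.
\end{enumerate}
\end{theorem}

Thus ASI algorithms account for \emph{all} positive results in the computable combinatorics of these problems. A computable theorem can be carried over to the descriptive setting without looking at its proof:

\begin{cor}\label{cor:transfer}
Suppose a homomorphism problem is in $\HComp$, or has a randomized LOCAL algorithm using $o(n)$ rounds. Let $G$ be a Borel instance on a Polish space.
\begin{enumerate}
    \item $G$ has a Baire measurable solution.
    \item $G$ has a $\mu$-measurable solution for each Borel probability measure $\mu$ making $G$ $\mu$-hyperfinite.
    \item $G$ has a Borel solution if $\asi(G) \leq 1$.
\end{enumerate}
Given an algorithm using $o(n^{1/s})$ rounds, $\asi(G) \leq s$ is enough in (3).
\end{cor}

For comparison, the general transfer theorems of Bernshteyn \cite{bernshteyn} and of Bernshteyn and Weilacher \cite{BW} apply to all locally checkable problems, but require $o(\log n)$ rounds. The bound $o(n)$ above cannot be relaxed to $O(n)$, as $(K_2,K_2)$ shows. On the computable side, Weilacher \cite{Wtrees} proved that computable and Baire measurable solvability agree for local problems on regular forests. They are known to differ on grids \cite{BBLW}.

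Theorem \ref{thm:main} also classifies these problems from the distributed point of view:

\begin{cor}\label{cor:local}
Let $h = h(A,B)$. If $h$ is finite, the deterministic and randomized LOCAL complexities of $(A,B)$ both lie between $\Omega(n^{1/(h+1)})$ and $\tilde O(n^{1/(h+1)})$. Otherwise they are $O(n^\eps)$ for every $\eps > 0$. The first case always holds when $A$ and $B$ are graphs with at least one edge.
\end{cor}

For pairs of complete graphs, this is the main theorem of Coiteux-Roy et al.\ \cite{quantum} in the classical models. Finally, computing heights of examples answers Question 1 of \cite{QW}, and shows that the vertex coloring bound of \cite{CJMST,QW} is the best an ASI algorithm can achieve:

\begin{cor}\label{cor:strict}
Let $s \geq 1$ and $q \geq k \geq 2$. Then $(K_k,K_q) \in \ASI(s)$ if and only if $q \geq (s+1)(k-1)+1$. In particular, $\ASI_c(s) \not\subset \ASI(s+1)$, so both hierarchies are strict.
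\end{cor}

We do not settle the corresponding Borel question from \cite{CJMST}, namely whether some locally finite Borel graph has $1 < \asi(G) < \infty$.

The joins have two ancestors. For $s=1$ they are a variant of the ``pinch'' which Larose, Loten, and Tardif \cite{LLT} used to characterize finite duality. For graphs they are a variant of Bogdanov's iterated joins \cite{bogdanov}, which supply the lower bounds in \cite{quantum}. The point of this paper is that they are universal: an ASI witness on an instance produces a homomorphism into a join. Consequently they are the only obstructions, for every pair $(A,B)$ and in all three models.

Theorem \ref{thm:main} is proved in Section \ref{sec:joins}. Section \ref{sec:examples} contains examples. There we prove Corollary \ref{cor:strict}, show that membership in $\ASI(2)$ is undecidable, and answer Question 2 of \cite{QW} on acyclic graphs. Section \ref{sec:questions} collects open problems and two short counterexamples.

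\section{Joins}\label{sec:joins}

\subsection{Basic Definitions}

We write $\rho_G$ for the path metric of $G$, $B_G(X,r)$ for the set of vertices within distance $r$ of $X$, and $G^r$ for the graph joining distinct vertices at distance at most $r$. The next definition is from \cite{QW}.

\begin{definition}
Let $s \in \omega$ and $r \geq 1$. An \textit{ASI-$s$ witness with scale $r$} is a partition $U_0,\ldots,U_s$ of $V(G)$ such that each $G^r \res U_i$ has finite components. We call these components \textit{cells}. Two cells are \textit{adjacent} if their distance is at most $r$. For a cell $C$, let $W_t(C)$ be the union of the cells reachable from $C$ in at most $t$ steps.

An \textit{ASI-$s$ algorithm} with scale $r$ and $t$ stages is an isomorphism invariant rule for coloring a cell $C$. Its input is $C$ together with the restriction of $(G,<,U_0,\ldots,U_s)$ to $W_t(C)$, where $<$ is a linear order of $V(G)$. It \textit{solves} a problem if coloring all cells by this rule gives a solution, for every instance, order, and witness with scale $r$. The class $\ASI(s)$ consists of the problems solved by some such rule, and $\ASI_c(s)$ of those solved by a computable one.
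\end{definition}

We will use the following observation twice:
\begin{itemize}
    \item[$(*)$] In two stages, a cell $C$ can determine each cell $D$ meeting $B_G(C,r)$, the structure induced on $B_G(D,r)$, and all distances up to $r$ from points of $D$.
\end{itemize}
Indeed, $B_G(D,r) \subset W_2(C)$, so every path of length at most $r$ starting in $D$ is visible to $C$.

For a locally finite Borel graph, $\asi(G) \leq s$ means that $G$ has a Borel ASI-$s$ witness with every scale. Part (2) of the next theorem rests on \cite{CM,CJMST}.

\begin{theorem}[{\cite[Theorems 2.9, 2.10, 2.13]{QW}}]\label{thm:QW}
\leavevmode
\begin{enumerate}
    \item A problem in $\ASI(s)$ has a Borel solution on every Borel instance $G$ with $\asi(G) \leq s$.
    \item A problem in $\ASI(1)$ has a Baire measurable solution on every Borel instance, and a $\mu$-measurable solution on every $\mu$-hyperfinite one.
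    \item $\ASI_c(1) \subset \HComp$.
\end{enumerate}
\end{theorem}

For the rest of this section, fix a homomorphism problem $(A,B)$. Each $\tau$-structure we build is regarded as a $\tau$-graph by joining distinct elements which occur in a common tuple. If $A$ is a graph, these structures and their induced substructures are ordinary graphs, so our proofs cover both conventions in Definition \ref{def:problem}.

\begin{definition}\label{def:join}
Let $s \in \omega$ and $N \geq 1$. The elements of the \textit{join} $J_{s,N}(A)$ are the pairs $(w,a)$ with
$$w \in \{0,\ldots,N\}^{s+1}, \qquad \max_{i \leq s} w_i = N, \qquad a \in A^{\supp(w)},$$
where $\supp(w) = \{i \leq s \mid w_i > 0\}$. A tuple $((w^1,a^1),\ldots,(w^k,a^k))$ belongs to the relation $R$ if for every $i \leq s$,
\begin{enumerate}
    \item the numbers $w_i^1,\ldots,w_i^k$ differ pairwise by at most 1, and
    \item the partial tuple $(a_i^1,\ldots,a_i^k)$, whose $j$-th entry is defined when $w_i^j>0$, can be completed to an element of $R^A$.
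\end{enumerate}
The \textit{height} of $(A,B)$ is
$$h(A,B) = \sup\{s \mid J_{s,N}(A) \to B \text{ for some } N\}.$$
\end{definition}

The vectors $w$ form a discrete $s$-dimensional simplex, and $w_i$ should be read as the weight given to the $i$-th copy of $A$. Note that $J_{0,N}(A) \cong A$, and that appending a zero weight embeds $J_{s,N}(A)$ in $J_{s+1,N}(A)$. Hence $h(A,B) \geq s$ if and only if $J_{s,N}(A) \to B$ for some $N$.

\begin{lemma}\label{lem:basic}
Let $J = J_{s,N}(A)$, and let $H_i$ be the $\tau$-graph induced by $J$ on $\{(w,a) \mid w_i>0\}$.
\begin{enumerate}
    \item Each $w_i$ changes by at most 1 along an edge of $J$.
    \item Each $H_i$ is an instance of $(A,B)$.
    \item For each tuple in a relation of $J$, there is an $i$ such that all of its entries have $w_i \geq N-1$.
    \item $J$ has at most $(s+1)|A|^{s+1}(N+1)^s$ elements, and maximum degree at most $(3|A|)^{s+1}$.
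\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the first clause of Definition \ref{def:join}. By the second clause, $(w,a) \mapsto a_i$ is a homomorphism $H_i \to A$, giving (2). For (3), take $i$ such that the first entry has $w_i = N$. For (4), there are at most $(s+1)(N+1)^s$ weight vectors, each has at most $3^{s+1}$ weight vectors within distance 1 in every coordinate, and each carries at most $|A|^{s+1}$ elements.
\end{proof}

\subsection{From Joins to ASI Algorithms and Back}

We begin with universality. The weights in the proof are those of the usual map from a space to the nerve of a cover.

\begin{lemma}\label{lem:join_to_ASI}
If $J_{s,N}(A) \to B$, then $(A,B) \in \ASI_c(s)$. Two stages and scale $2N$ suffice.
\end{lemma}

\begin{proof}
Let $G$ be an ordered instance and $U_0,\ldots,U_s$ a witness with scale $2N$. For each cell $C$, let $\phi_C$ be the lexicographically least homomorphism from the finite structure $G \res B_G(C,N)$ to $A$, with respect to a fixed order of $A$. One exists since $G \to A$. For $x \in V(G)$ and $i \leq s$, put
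$$w_i(x) = \max\{0, N - \rho_G(x,U_i)\}.$$
As the $U_i$ cover $V(G)$, we have $\max_i w_i(x) = N$. If $w_i(x)>0$, exactly one cell $C \subset U_i$ has $\rho_G(x,C) \leq N-1$, and we put $a_i(x) = \phi_C(x)$.

We claim that $x \mapsto (w(x),a(x))$ is a homomorphism $G \to J_{s,N}(A)$. Let $(x_1,\ldots,x_k) \in R^G$ and $i \leq s$. The $x_j$ are pairwise at distance at most 1, so clause (1) of Definition \ref{def:join} holds. If every $w_i(x_j)$ is zero, clause (2) only asks that $R^A \neq \emptyset$, which follows from $G \to A$. Otherwise some $x_j$ is within $N-1$ of a cell $C \subset U_i$, and the whole tuple lies in $B_G(C,N)$. Any cell of $U_i$ within $N-1$ of another entry is within $2N-1$ of $C$, and so equals $C$. Therefore $(\phi_C(x_1),\ldots,\phi_C(x_k)) \in R^A$ is the required completion.

The algorithm outputs the composition of this map with a fixed homomorphism $J_{s,N}(A) \to B$. By $(*)$ this takes two stages, and it involves only finite searches. (On inputs which do not come from an instance, it may return a default value.)
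\end{proof}

The converse holds because a join is $s$-dimensional and looks locally like an instance.

\begin{lemma}\label{lem:ASI_to_join}
If $(A,B) \in \ASI(s)$, then $J_{s,N}(A) \to B$ for some $N$.
\end{lemma}

\begin{proof}
Suppose the algorithm has scale $r$ and $t$ stages. Let
$$m = 2r+1, \qquad L = (s+1)m, \qquad N = (t+1)(2L+r)+2,$$
and order $J = J_{s,N}(A)$ arbitrarily. For $x = (w,a) \in J$ and $1 \leq l \leq s$, let $u_l(x) = w_l - w_0$. Split the residues mod $L$ into the $s+1$ blocks $[jm,(j+1)m)$. Some block contains none of the $s$ numbers $u_l(x)$, and we place $x$ in $U_j$ for the least such $j$. Since $J$ is finite, this partition is a witness with scale $r$.

Along an edge of $J^r$, each $u_l$ changes by at most $2r<m$. Within a cell of $U_j$ it therefore cannot cross a copy of the $j$-th block, and so it varies by less than $L$. We have $w_0 = N - \max\{0,u_1,\ldots,u_s\}$ and $w_l = w_0+u_l$, so every weight varies by at most $2L$ on a cell.

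Although $J$ need not be an instance, we may apply the rule to it. Call the resulting coloring $c$. Let $c_i$ be the coloring which the rule produces on $H_i$, with the restricted order and partition. By Lemma \ref{lem:basic}, $c_i$ is a homomorphism to $B$.

Suppose $x$ has $w_i \geq N-1$, and let $C$ be its cell in $J$. On $B_J(W_t(C),r)$ we have
$$w_i \geq N - 1 - 2L - t(r+2L) - r = 1.$$
So this ball is contained in $H_i$. It follows that the cells making up $W_t(C)$ are also cells of $H_i$, with the same adjacencies, and that $W_t(C)$ is the same whether computed in $J$ or in $H_i$. Thus $c(x) = c_i(x)$. Every element of $J$ has some weight equal to $N$, so $c$ takes values in $B$. By Lemma \ref{lem:basic}(3), $c$ agrees with a single $c_i$ on any given tuple, so $c$ is a homomorphism.
\end{proof}

\subsection{From Joins to Distributed Complexity}

In the LOCAL model, the $n$ vertices of a finite instance have distinct identifiers and know $n$. They exchange messages with their neighbors for $T(n)$ rounds, and then each outputs an element of $B$. A randomized algorithm also has private random bits at each vertex. We require only that it find a solution with probability at least $1/2$.

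The upper bound uses the following network decomposition theorem.

\begin{theorem}[\cite{quantum}]\label{thm:decomposition}
Fix an integer $\alpha \geq 1$. There is a deterministic LOCAL algorithm which, in $\tilde O(n^{1/\alpha})$ rounds, partitions any $n$-vertex graph into $\alpha$ sets whose connected components have diameter $\tilde O(n^{1/\alpha})$ in the metric of the whole graph.
\end{theorem}

\begin{lemma}\label{lem:upper}
Every problem in $\ASI(s)$ has a deterministic LOCAL algorithm using $\tilde O(n^{1/(s+1)})$ rounds.
\end{lemma}

\begin{proof}
Let the ASI algorithm have scale $r$ and $t$ stages. Run Theorem \ref{thm:decomposition} on $G^r$ with $\alpha = s+1$. This gives a witness with scale $r$ whose cells have diameter at most some $d = \tilde O(n^{1/(s+1)})$. Order the vertices by identifier. Each vertex can now find its color by collecting its ball of radius $(t+1)(d+r)$.
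\end{proof}

For the lower bound we run the algorithm on a structure with no solution. This method goes back to Linial \cite{linial}, and we amplify the error as in \cite{quantum}.

\begin{lemma}\label{lem:lower}
If $h(A,B) < s < \omega$, every randomized LOCAL algorithm for $(A,B)$ needs $\Omega(n^{1/s})$ rounds.
\end{lemma}

\begin{proof}
Suppose the algorithm uses $T$ rounds on $n$-vertex instances. Let $N = T+3$ and $J = J_{s,N}(A)$. By Lemma \ref{lem:basic}(4), it is enough to show that $n < (s+1)|J|$.

If not, take $s+1$ disjoint copies of $J$, add isolated vertices in no relations to reach $n$ vertices, assign identifiers, and run the algorithm for $T$ rounds. Since $J \not\to B$, the output violates some tuple in every copy. By Lemma \ref{lem:basic}(3), for the $j$-th copy there is an index $i(j)$ for which the following event $E_j$ has probability at least $1/(s+1)$: the output violates a tuple of that copy all of whose entries have $w_{i(j)} \geq N-1$.

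The ball of radius $T+1$ around such a tuple lies in $H_{i(j)}$. Now replace the $j$-th copy by $H_{i(j)}$ for each $j$, turning the discarded elements into isolated vertices in no relations. The result is an $n$-vertex instance. The events $E_j$ are unaffected, and they are independent because they concern different copies. So the algorithm succeeds with probability at most $(1-\frac{1}{s+1})^{s+1} < \frac12$, a contradiction.
\end{proof}

Both Lemma \ref{lem:ASI_to_join} and Lemma \ref{lem:lower} use the algorithm only on finite instances of maximum degree at most $(3|A|)^{s+1}$.

\subsection{From Computable Combinatorics to ASI Algorithms}

We first restate the condition $h(A,B) \geq 1$. Let $X$ be a $\tau$-structure and $I$ an interval of integers. The \textit{cylinder} $X \times I$ is the structure in which $((x_1,j_1),\ldots,(x_k,j_k))$ belongs to $R$ when $(x_1,\ldots,x_k) \in R^X$ and the $j_l$ differ pairwise by at most 1. Homomorphisms $f,g : X \to B$ are \textit{homotopic}, written $f \simeq g$, if some homomorphism $X \times [0,L] \to B$ restricts to $f$ on layer $0$ and to $g$ on layer $L$. This is an equivalence relation, and it is preserved by composition with homomorphisms on either side. Let $\pi_0,\pi_1 : A^2 \to A$ be the projections from the product structure.

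\begin{lemma}\label{lem:homotopy}
We have $h(A,B) \geq 1$ if and only if $f\pi_0 \simeq f\pi_1$ for some homomorphism $f : A \to B$. This condition is decidable.
\end{lemma}

\begin{proof}
Suppose $F : J_{1,N}(A) \to B$ is a homomorphism. Let $w(j) = (N,j)$ for $0 \leq j \leq N$, and $w(j) = (2N-j,N)$ for $N \leq j \leq 2N$. Then
$$(a,j) \mapsto F\big(w(j), a \res \supp(w(j))\big)$$
is a homomorphism $A^2 \times [0,2N] \to B$. Its end layers have the form $f_0\pi_0$ and $f_1\pi_1$. Restricting to the diagonal of $A^2$ shows that $f_0$ and $f_1$ are homotopic homomorphisms. Hence $f_0\pi_0 \simeq f_1\pi_1 \simeq f_0\pi_1$.

Conversely, let $H : A^2 \times [0,N] \to B$ be a homotopy from $f\pi_0$ to $f\pi_1$, where we may take $N \geq 1$. For $(w,a) \in J_{1,N}(A)$, set $F(w,a) = H(\bar a,w_1)$, where $\bar a \in A^2$ is any completion of $a$. The completion does not matter: if $a_1$ is missing then $w_1=0$, and if $a_0$ is missing then $w_1=N$. Given a tuple of $J_{1,N}(A)$, use the completions provided by Definition \ref{def:join}. They give a tuple of the cylinder, so $F$ is a homomorphism.

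Finally, there are only finitely many homomorphisms $A^2 \to B$, and homotopy among them is the transitive closure of homotopy with $L=1$.
\end{proof}

Let $\varphi_e$ be the $e$-th partial computable function. Recall that an oracle has \textit{PA degree} if it computes a set which contains $\{e \mid \varphi_e(e)=0\}$ and is disjoint from $\{e \mid \varphi_e(e)=1\}$. No such set is computable. The construction below, in which two pieces are grown separately and joined later, follows a pattern of Bean \cite{bean} and Schmerl \cite{schmerl}.

\begin{lemma}\label{lem:PA}
If $h(A,B) = 0$, there is a highly computable instance of bounded degree all of whose solutions have PA degree.
\end{lemma}

\begin{proof}
Let $t(e)$ be the halting time of $\varphi_e(e)$ if it halts with output 0 or 1, and $\infty$ otherwise. Let $I_e = \{j \in \omega \mid j \leq t(e)\}$. Start with the disjoint union $G_e$ of the cylinders $A^2 \times I_e$ and $A \times I_e$.

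If $t = t(e)$ is finite and $\varphi_e(e) = i$, define $p_e : A^2 \times [0,2t+1] \to G_e$ by
$$p_e(b,j) = \begin{cases} (b,j) & \text{if } j \leq t,\\ (\pi_i(b),\,2t+1-j) & \text{if } j>t, \end{cases}$$
and add to $G_e$ the images of all tuples under $p_e$. This makes $p_e$ a homomorphism, and the only new tuples lie in the two layers numbered $t$. The map sending $(b,j)$ to $\pi_i(b)$ on the first cylinder and $(a,j)$ to $a$ on the second is a homomorphism $G_e \to A$. If $t(e) = \infty$ we add nothing, and the same map works with $i=0$.

So the disjoint union $G$ of the $G_e$ is an instance, and its degree is bounded in terms of $|A|$. Running $\varphi_e(e)$ for $j+1$ steps decides whether layer $j$ of $G_e$ exists and lists all tuples meeting it. Hence $G$ is highly computable.

Let $c$ be a solution. Let $g_e : A^2 \to B$ and $f_e : A \to B$ be its restrictions to the two layers of $G_e$ numbered 0. Since homotopy of maps $A^2 \to B$ is given by a finite table, $c$ computes the set
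$$S = \{e \mid g_e \simeq f_e\pi_0\}.$$
If $\varphi_e(e) = i \in \{0,1\}$, then $c \circ p_e$ is a homotopy from $g_e$ to $f_e\pi_i$. By Lemma \ref{lem:homotopy}, $f_e\pi_0 \not\simeq f_e\pi_1$. Thus $e \in S$ when $i=0$, and $e \notin S$ when $i=1$.
\end{proof}

The main results now follow:

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:join_to_ASI} gives $(1) \Rightarrow (2)$, and $(2) \Rightarrow (3)$ is trivial. Lemma \ref{lem:ASI_to_join} gives $(3) \Rightarrow (1)$. Next, $(3) \Rightarrow (4)$ is Lemma \ref{lem:upper}, $(4) \Rightarrow (5)$ is trivial, and $(5) \Rightarrow (1)$ is Lemma \ref{lem:lower}. For $s=1$, we get $(2) \Rightarrow (6)$ from Theorem \ref{thm:QW}, $(6) \Rightarrow (1)$ from Lemma \ref{lem:PA}, and decidability from Lemma \ref{lem:homotopy}.
\end{proof}

Corollary \ref{cor:transfer} is the combination of Theorems \ref{thm:main} and \ref{thm:QW}. The bounds in Corollary \ref{cor:local} come from Lemmas \ref{lem:join_to_ASI} and \ref{lem:upper} with $s \leq h$, and from Lemma \ref{lem:lower} with $s = h+1$. Its last sentence is proved below.

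\section{Examples}\label{sec:examples}

\subsection{Vertex Coloring}

Let $S$ be the unit sphere of a normed space of dimension $d+1$, and let $0<\eps<1$. The graph on $S$ joining $v$ to $v'$ when $\|v+v'\| < \eps$ is called a \textit{Borsuk graph of dimension $d$}. It has no proper $(d+1)$-coloring. Indeed, by the Lusternik--Schnirelmann form of the Borsuk--Ulam theorem \cite{matousek}, the closure of one of $d+1$ color classes would contain a pair of antipodal points.

The chromatic bound given by the next lemma was proved by Bogdanov \cite{bogdanov} for his joins, using neighborhood complexes. For ours there is a direct argument.

\begin{lemma}\label{lem:borsuk}
For $k \geq 2$, some Borsuk graph of dimension $(s+1)(k-1)-1$ has a homomorphism to $J_{s,N}(K_k)$.
\end{lemma}

\begin{proof}
Consider the space of tuples $v = (v_0,\ldots,v_s)$, where each $v_i \in \mathbb{R}^k$ has coordinate sum zero. Give it the supremum norm, and let $\eps = 1/(Nk)$. For a unit vector $v$, put $w_i = \lfloor N\|v_i\| \rfloor$, so that $\max_i w_i = N$. If $w_i>0$, let $a_i$ be a position where $v_i$ is largest. Since $\|v_i\| \geq 1/N$ and the coordinates sum to zero, $v_i(a_i) \geq \eps$.

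Suppose $\|v+v'\| < \eps$, and let $(w',a')$ be the pair assigned to $v'$. Then $|w_i - w_i'| \leq 1$ for each $i$. If both weights are positive, then $v_i'(a_i) < 0 < v_i'(a_i')$, and so $a_i \neq a_i'$. If not, clause (2) of Definition \ref{def:join} holds because $K_k$ has no isolated vertices. Thus $(w,a)$ and $(w',a')$ are adjacent.
\end{proof}

\begin{theorem}\label{thm:cliques}
For $q \geq k \geq 2$, we have $h(K_k,K_q) = \left\lfloor \frac{q-1}{k-1} \right\rfloor - 1$.
\end{theorem}

\begin{proof}
If $h(K_k,K_q) \geq s$, then $q \geq (s+1)(k-1)+1$ by Lemma \ref{lem:borsuk}. Conversely, for such $q$ the problem is in $\ASI_c(s)$ by \cite[Theorem 3.2]{QW}, so its height is at least $s$ by Lemma \ref{lem:ASI_to_join}.
\end{proof}

This proves Corollary \ref{cor:strict}, with $(K_2,K_{s+2})$ separating $\ASI_c(s)$ from $\ASI(s+1)$. It also finishes Corollary \ref{cor:local}. If $A \to B$ are graphs with edges, an algorithm for $(A,B)$ gives one for $(K_2,K_{\chi(B)})$, and so $h(A,B) \leq \chi(B)-2$.

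\subsection{Perfect Graphs}

By \cite[Theorem 3.5]{QW}, an ASI-$s$ algorithm can color $k$-colorable perfect graphs with $k+s$ colors. This is not a homomorphism problem, but our lower bounds still apply to it.

\begin{prop}
Let $s \geq 1$ and let $k \geq 2$ be even. The problem of $(k+s-1)$-coloring $k$-colorable perfect graphs is not in $\ASI(s)$.
\end{prop}

\begin{proof}
Write $k = 2a$. Given a bipartite graph $G$, form $G'$ by replacing each vertex with a clique of size $a$, and each edge with a complete bipartite graph. Then $G'$ is $k$-colorable, and it is perfect by Lov\'asz's replication lemma \cite{lovasz}. An order and a witness for $G$ lift to $G'$, and the cells of $G'$ are the lifts of those of $G$, with the same adjacencies. So an ASI-$s$ algorithm on $G'$ can be simulated on $G$.

If the problem were in $\ASI(s)$, we could thus assign to each $x \in V(G)$ an $a$-element set $S_x \subset \{0,\ldots,2a+s-2\}$, with adjacent vertices receiving disjoint sets. Give $x$ the color $\min(S_x \cup \{s\})$. This coloring is proper, since $\{s,\ldots,2a+s-2\}$ is too small to contain two disjoint $a$-element sets. Hence $(K_2,K_{s+1}) \in \ASI(s)$, contrary to Corollary \ref{cor:strict}.
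\end{proof}

\subsection{Bipartite Instances}

When $A = K_2$, the height is a familiar topological parameter of $B$; compare \cite{ST}.

\begin{lemma}\label{lem:coindex}
Let $B$ be a finite graph with an edge. Then $h(K_2,B) \geq s$ if and only if some Borsuk graph of dimension $s$ has a homomorphism to $B$.
\end{lemma}

\begin{proof}
The forward direction is Lemma \ref{lem:borsuk}. For the other, radial projection is odd and uniformly continuous, so after shrinking $\eps$ we may assume that the norm is the supremum norm on $\mathbb{R}^{s+1}$. Name the vertices of $K_2$ by $\pm 1$. Send $(w,a)$ to the unit vector with coordinates $a_iw_i/N$, interpreted as 0 when $w_i=0$. The images of adjacent vertices have a sum of norm at most $1/N$. So for $N > 1/\eps$ this maps $J_{s,N}(K_2)$ homomorphically to the Borsuk graph.
\end{proof}

We use this to show that the decidability in Theorem \ref{thm:main} stops at the first level. The first half of the proof is a version of the fact that graphs realize all finite free $\mathbb{Z}/2$-complexes up to homotopy \cite{csorba}.

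\begin{theorem}\label{thm:undecidable}
It is undecidable whether a given finite graph $B$ with an edge satisfies $(K_2,B) \in \ASI(2)$. Equivalently, it is undecidable whether bipartite graphs can be mapped to $B$ in $o(\sqrt n)$ rounds.
\end{theorem}

\begin{proof}
Let $Y$ be a double cover of a nonempty finite simplicial complex with $m$ vertices. Place the two lifts of the $i$-th vertex at $\pm e_i \in \mathbb{R}^m$. This realizes $Y$ as a subcomplex of the $\ell^1$ unit sphere, with the deck transformation acting as $y \mapsto -y$. Let $M = 20m$ and $\delta = 3/M$. Let $B$ be the graph on $Y \cap M^{-1}\mathbb{Z}^m$ joining $y$ to $y'$ when $\|y+y'\|_\infty \leq \delta$. Each $y$ is joined to $-y$, and there are no loops since $\|y\|_\infty \geq 1/m$.

We claim that $h(K_2,B) \geq s$ if and only if there is a continuous odd map $S^s \to Y$. Every point of $Y$ is within $1/M$ of a vertex of $B$ in the supremum norm, by rounding barycentric coordinates. Rounding a continuous odd map therefore gives a homomorphism to $B$ from the Borsuk graph, once $\eps$ is small enough, and Lemma \ref{lem:coindex} applies.

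Conversely, let $F$ be a homomorphism to $B$ from a Borsuk graph of dimension $s$ with parameter $\eps$. Choose a finite symmetric subset $P$ of the sphere whose open $\eps$-balls cover the sphere. Let $\lambda_p(v)$ be proportional to $\max\{0,\eps - \|v-p\|\}$, with $\sum_{p \in P} \lambda_p(v) = 1$. The map
$$g(v) = \sum_{p \in P} \lambda_p(v)\, \frac{F(p) - F(-p)}{2}$$
is continuous and odd. If $\lambda_p(v)>0$, then $-p$ is adjacent to both $v$ and $p$. It follows that $\|g(v) - F(v)\|_\infty \leq 2\delta$. Now move each coordinate of $g(v)$ towards zero by $2\delta$, stopping at zero. Wherever a coordinate survives, that coordinate of $F(v)$ is nonzero and has the same sign. At least one survives, as $1/m > 4\delta$. After $\ell^1$ normalization we thus get a point in a face of the simplex containing $F(v)$. This defines a continuous odd map to $Y$, proving the claim.

Fix a finitely presented torsion free group $H$ with unsolvable word problem \cite{collins}. Given a word $u$ in its generators, let
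$$P_u = \langle H, z \mid z^2 = u \rangle.$$
Sending $z$ to 1 and $H$ to 0 defines a homomorphism $P_u \to \mathbb{Z}/2$. From $u$ we can compute a finite simplicial complex with fundamental group $P_u$, the corresponding double cover $Y$, and the graph $B$.

Odd maps $S^2 \to Y$ are the lifts of those maps from $\mathbb{RP}^2$ to the base complex which send the generating loop to an element outside the kernel. Since $\mathbb{RP}^2$ is a circle with a disk attached along its double, such a map exists if and only if some element outside the kernel has square 1. If $u=1$ in $H$, then $z$ is such an element. If $u \neq 1$, then $P_u$ is an amalgamated product of the torsion free groups $H$ and $\mathbb{Z}$, and so is torsion free. Hence $h(K_2,B) \geq 2$ exactly when $u=1$, and Theorem \ref{thm:main} finishes the proof.
\end{proof}

\subsection{Constraint Satisfaction Problems}

When $A=B$, Theorem \ref{thm:main} gives a dichotomy in classical terms. A finite structure $A$ has \textit{finite duality} if there are finitely many finite structures such that a finite $X$ maps to $A$ exactly when none of them maps to $X$.

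\begin{cor}
If $A$ has finite duality, then $(A,A) \in \HComp$. Otherwise $(A,A)$ has a highly computable instance of bounded degree whose solutions all have PA degree.
\end{cor}

\begin{proof}
Both statements depend only on the homomorphic equivalence class of $A$. So we may assume that $A$ is a core, i.e.\ that all its endomorphisms are automorphisms. By Lemma \ref{lem:homotopy}, $h(A,A) \geq 1$ then means that $\pi_0 \simeq \pi_1$. Larose, Loten, and Tardif \cite{LLT} proved that a core has finite duality if and only if its two projections are connected in this sense. Now apply Theorem \ref{thm:main} and Lemma \ref{lem:PA}.
\end{proof}

\subsection{Acyclic Graphs}

Question 2 of \cite{QW} asks whether, for $s>1$, acyclic graphs can be $(s+1)$-colored by an ASI-$s$ algorithm. A negative answer was proposed there as a route to strictness. The answer is in fact positive, because the hierarchy stops at level $d$ on any class of dimension $d$.

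Say that a class of structured graphs has \textit{asymptotic dimension at most $d$} if there is a function $D$ such that each member has, for each $r$, an ASI-$d$ witness with scale $r$ whose cells have diameter at most $D(r)$. The following is the standard finite union argument for asymptotic dimension, which was used for a similar purpose in \cite{CJMST}.

\begin{prop}\label{prop:collapse}
Suppose the instances of a coloring problem form a class of asymptotic dimension at most $d$. If the problem is in $\ASI(d)$, it is in $\ASI(s)$ for every $s$. The same holds for $\ASI_c$.
\end{prop}

\begin{proof}
Let the given algorithm have scale $r$ and $t$ stages. Put $M_{-1}=0$, and for $0 \leq i \leq s$ put
$$r_i = M_{i-1}+2r, \qquad M_i = D(r_i) + 2M_{i-1} + 2r.$$
Let $U_0,\ldots,U_s$ be a witness with scale $R = (t+1)(M_s+r)$. Each cell of $U_i$ chooses the lexicographically least coloring of itself with $d+1$ colors whose monochromatic $G^{r_i}$-components have diameter at most $D(r_i)$. Such a coloring exists by hypothesis, and it can be recognized from distances up to $R$. Distinct cells of $U_i$ are more than $r_i$ apart, so the combined coloring of $U_i$ has the same property. Let $V_0,\ldots,V_d$ be the color classes in $V(G)$.

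We check by induction on $i$ that the $G^r$-components of $V_j \cap (U_0 \cup \cdots \cup U_i)$ have diameter at most $M_i$. Consider a $G^r$-path in this set which meets $U_i$. Consecutive visits to $U_i$ are at distance at most $M_{i-1}+2r = r_i$, so any two visits are within $D(r_i)$ of each other. Every other vertex of the path is within $M_{i-1}+r$ of a visit. This gives the bound, and paths avoiding $U_i$ are covered by the inductive hypothesis.

So $V_0,\ldots,V_d$ is an ASI-$d$ witness with scale $r$ and cells of diameter at most $M_s$. When the given algorithm is run with this witness, its output at $x$ is determined by the data on $B_G(x,R)$. By $(*)$, the original cell of $x$ can compute these data in two stages.
\end{proof}

\begin{cor}
The problem of 3-coloring acyclic graphs is in $\ASI_c(s)$ for every $s$.
\end{cor}

\begin{proof}
It is in $\ASI_c(1)$, since $(K_2,K_3)$ is. To see that acyclic graphs have asymptotic dimension at most 1, root each component and partition by the parity of $\lfloor \text{depth}/r \rfloor$. A cell is confined to the depths in one interval $[jr,(j+1)r)$, and its vertices have a common ancestor at depth $\max\{0,(j-1)r\}$. So $D(r) = 4r$ works.
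\end{proof}

\section{Further questions}\label{sec:questions}

\subsection{The Borel Hierarchy}

An ASI algorithm receives a witness at one scale, whereas a Borel construction may combine witnesses at infinitely many. This is why Corollary \ref{cor:strict} does not produce a Borel graph with $1 < \asi(G) < \infty$. It does single out a test case:

\begin{question}
Does every bipartite locally finite Borel graph $G$ with $\asi(G) \leq 2$ have a Borel 3-coloring?
\end{question}

A counterexample would have asymptotic separation index exactly 2. By Corollary \ref{cor:strict}, a positive answer cannot come from an ASI-2 algorithm.

\subsection{Other Converses}

Corollary \ref{cor:transfer} cannot be reversed for all pairs $(A,B)$. Let $A$ be $\{0,1\}$ with the relation $\leq$ and a unary predicate for each element. Every Borel instance of $(A,A)$ has a Borel solution: assign 1 exactly to the vertices which can be reached along $\leq$ from a vertex carrying the predicate for 1. On the other hand, $(b,j)$ and $(b,j+1)$ are related by $\leq$ in both directions in a cylinder over $A^2$, so homotopic maps $A^2 \to A$ are equal. The only endomorphism of $A$ is the identity, so $h(A,A) = 0$ by Lemma \ref{lem:homotopy}. This example depends on the rigidity of $A$, which suggests the following:

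\begin{question}
Suppose every Borel instance of $(K_k,B)$ has a Baire measurable solution. Must $h(K_k,B) \geq 1$?
\end{question}

For complete graphs $B$ this holds by \cite{W2ends} and Theorem \ref{thm:cliques}. At the other end of the hierarchy, Corollary \ref{cor:local} leaves a gap:

\begin{question}
Does every homomorphism problem of infinite height have a LOCAL algorithm using polylogarithmically many rounds?
\end{question}

\subsection{Toast}

Question 7 of \cite{QW} asks whether $\asi(G) \leq 1$ implies that $G$ has a Borel $r$-toast for every $r$. An $r$-toast is defined there as a family of finite \emph{connected} sets such that any two vertices in the same component share a member, and any two members are either at distance at least $r$ or nested with a margin of $r$. With this definition the answer is no.

\begin{prop}
There is a locally finite acyclic Borel graph $G$ with $\asi(G) \leq 1$ and no Borel 3-toast.
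\end{prop}

\begin{proof}
Let $X_n = \prod_{i \geq n} \{0,1\}^i$ and $V(G) = \bigsqcup_n X_n$. Join each $z \in X_n$ to its restriction in $X_{n+1}$, which we call its parent. Partitioning by the parity of $\lfloor n/r \rfloor$ gives a Borel witness with scale $r$, since the vertices of a cell have a common ancestor and each vertex has finitely many descendants.

Suppose there were a Borel 3-toast. Each member, being finite and connected, has a unique highest vertex, which we call a top. The set of tops is Borel. Two siblings cannot both be tops, as the corresponding members would be disjoint and at distance 2. So for uniformly random $z \in X_0$, the ancestor of $z$ in $X_n$ is a top with probability at most $2^{-n}$. By the Borel--Cantelli lemma, some $z$ has only finitely many tops among its ancestors. But $z$ shares a member with each of its ancestors, a contradiction.
\end{proof}

This example uses both the connectedness requirement and unbounded degrees. It leaves open the version of the question in which members of a toast may be disconnected.

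\end{document}
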